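# Uniform Lang–Vojta inequalities for covers of semi-abelian varieties over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Xie–Yuan and Gao proved the geometric Bombieri–Lang conjecture for varieties finite over abelian varieties. We prove a stronger height inequality that holds for all algebraic points, is uniform in families, and allows any semi-abelian variety. Outside the special set, the height of a point is bounded linearly in the genus of its field of definition, the number of places where it is not integral, and the height of the variety. We also prove Vojta's inequality, truncated at level one, for varieties of maximal Albanese dimension, with an unspecified constant in front of these three terms.

## 1. Introduction

Throughout, $k$ is an algebraically closed field of characteristic $0$. Varieties are integral and quasi-projective. The curves $B$, $C$, $C_i$ are smooth, projective and connected over $k$. SNC means simple normal crossing.

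For a scheme $V$ of finite type over a field $K$, let $\mathrm{Sp}(V)\subset V(\overline K)$ be the union of the images of all non-constant morphisms from semi-abelian varieties to $V_{\overline K}$. If $V$ is finite over an abelian variety, this set is contained in the special set $\mathrm{Sp}_{\rm alg}(V)$ of [XY2]. A variety over an algebraically closed field has *maximal Albanese dimension* if it has a morphism to a semi-abelian variety that is generically finite onto its image.

### 1.1. Previous results

Let $K=k(B)$, and let $V$ be a $K$-variety finite over an abelian variety $A$.

* Xie and Yuan [XY2] proved that $(V\setminus\mathrm{Sp}_{\rm alg}(V))(K')$ is finite for each finite extension $K'/K$, if $A$ has trivial $\overline K/k$-trace. They treated hyperbolic $V$ in [XY1].
* Gao [G1] removed the trace assumption. He bounded the heights of rational points and deduced the geometric Bombieri–Lang conjecture for $V$.
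* Gao [G2] then proved the gcd inequality and Vojta's truncated abc inequality for rational points of $A$ itself.

In these results the variety and the field of definition of the points are fixed.

Bounds linear in the genus were known in other situations. Yamanoi [Y2] treated *constant* projective varieties of maximal Albanese dimension. McQuillan and Yamanoi proved Vojta's conjecture for curves (see [Y1]). For tori, toric varieties and classes of ramified covers of tori, see Corvaja–Zannier [CZ], Capuano–Turchet [CT] and Guo–Nguyen–Sun–Wang [GNSW]. The analogues for entire curves are due to Noguchi–Winkelmann–Yamanoi [NWY].

A proof of Vojta's conjecture was announced by Alpöge in December 2026. According to [T, §1.4], only statements were released, and the Bombieri–Lang statement among them concerns number fields. We do not use this announcement.

### 1.2. New results

Let $\pi:X\to T$ be a morphism of $k$-varieties. Fix compactifications $\overline X$ and $\overline T$ in projective spaces. View a point $x\in X(k(C))$ and its image $t=\pi(x)$ as morphisms $C\to\overline X$ and $C\to\overline T$. Then $x$ is a rational point of the fibre $X_t$ over $k(C)$. Put
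$$h(x)=\deg x^*\mathcal O(1),\qquad h(t)=\deg t^*\mathcal O(1),\qquad s(x)=\#\,x^{-1}(\overline X\setminus X),$$
$$\chi(x)=1+g(C)+s(x)+h(t).$$

**Theorem A.** *Suppose that every geometric fibre of $\pi$ admits a finite morphism to a semi-abelian variety. Then there is a constant $c$ such that*
$$h(x)\le c\,\chi(x)$$
*for every curve $C$ and every $x\in X(k(C))$ with $x\notin\mathrm{Sp}(X_{\pi(x)})$.*

**Theorem B.** *Suppose that $\overline X$ is smooth, that $\pi$ is dominant, and that the components of its geometric generic fibre have maximal Albanese dimension. Let $D$ be any SNC divisor on $\overline X$, and let $\varepsilon>0$. Then there are a constant $c$ and a closed subset $Z\subsetneq\overline X$ such that*
$$\deg x^*(K_{\overline X}+D)\le \#\,x^{-1}(D)+\varepsilon h(x)+c\,\chi(x)$$
*for every curve $C$ and every $x\in (X\setminus Z)(k(C))$.*

To compare these with §1.1, let $V$ be a geometrically integral variety over $K=k(B)$. Fix a projective compactification $\overline V$ with boundary $\partial$, a projective model of $\overline V$ over $B$, and an ample absolute Weil height $\mathrm{ht}$. For a finite extension $K'=k(C)$ of $K$ and $x\in V(K')$, put
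$$d(K')=\frac{g(C)}{[K':K]},\qquad N_D(x)=\frac{\#\{p\in C: x(p)\text{ lies in the closure of }D\}}{[K':K]}.$$

**Corollary 1.** *The following hold with constants and exceptional sets independent of $K'$.*

*(a) If $V_{\overline K}$ is finite over a semi-abelian variety, then all $x\in V(K')\setminus \mathrm{Sp}(V)$ satisfy*
$$\mathrm{ht}(x)\le c\,\bigl(1+d(K')+N_\partial(x)\bigr).\tag{LV}$$

*(b) Suppose that $\overline V$ is smooth and $V_{\overline K}$ has maximal Albanese dimension. Let $D\subset\overline V$ be an SNC divisor and let $\varepsilon>0$. Then, outside a proper closed subset,*
$$\mathrm{ht}_{K_{\overline V}+D}(x)\le N_D(x)+\varepsilon\,\mathrm{ht}(x)+c\,\bigl(1+d(K')+N_\partial(x)\bigr).$$

If $V$ is projective, then $N_\partial=0$. In that case (a) bounds the height of non-special points even over the maximal extension of $K$ unramified outside a given finite set. Part (b) with $K'=K$ is Vojta's abc conjecture [V] for rational points, on every smooth projective variety of maximal Albanese dimension over $K$. It also extends the gcd and abc inequalities of [G2] to algebraic points (§7).

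**Corollary 2.** *Let $X$ be finite over a projective abelian scheme $\mathcal A\to T$. For every $b$ there is $N$ such that*
$$\#\bigl(X_t(k(C))\setminus\mathrm{Sp}(X_t)\bigr)\le N$$
*for all $C$ and $t\in T(k(C))$ such that $g(C)+h(t)\le b$ and $\mathcal A_t$ has trivial $k(C)/k$-trace.*

This is a uniform version of the main theorem of [XY2], whose general case is reduced to transcendence degree one in [XY2, §3.3].

Uniformity also gives results beyond maximal Albanese dimension. Say that $V$ *satisfies Lang–Vojta* if (LV) holds, for all $K'$, outside a fixed proper closed subset.

**Corollary 3.** *Let $V\to V'$ be a dominant morphism of smooth, geometrically integral $K$-varieties. Suppose that the components of its geometric generic fibre are of log general type and of maximal Albanese dimension. If $V'$ satisfies Lang–Vojta (for example, if $V'$ is a point), then so does $V$. In particular, every smooth surface over $K$ of log general type with logarithmic irregularity at least $2$ satisfies Lang–Vojta.*

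Our constants are not effective. We do not obtain the sharp coefficient of the discriminant that Vojta conjectures for algebraic points.

### 1.3. Method

We take an ultraproduct of counterexamples, as in the globally valued fields of Ben Yaacov–Hrushovski [BH], and work over the field $F$ of functions of negligible height. The limit point lifts to the universal vector extension of a semi-abelian variety, where it solves a differential equation over $F$. We show that this equation has no proper invariant subvariety. This determines the behaviour of the point at every place, and Vojta's inequality then holds place by place.

Several ingredients are borrowed:

* The differential structure on the universal extension is Buium's [Bu].
* The jet argument in Proposition 4.2 follows an idea of Pillay–Ziegler [PZ].
* Lemma 4.1 is a form of the Manin–Chai theorem of the kernel [Ch, BP].
* The auxiliary function in Lemma 5.1 is modelled on algebraicity criteria for leaves of foliations [Bo] and on the codimension-two estimates in [NWY].
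* The principle that ramification forces tangency appears in [NWY, CZ, G1].

## 2. The limit field

### 2.1. Construction

Fix a set $I$ with an ultrafilter, curves $C_i$ of genus $g_i$ with function fields $K_i$, and real numbers $H_i>0$. Limits and the phrase "almost all $i$" refer to the ultrafilter. A family of numbers $(a_i)$ is *negligible* if $\lim a_i/H_i=0$. **Assume that $(1+g_i)$ is negligible.**

For $f=(f_i)$ in the ultraproduct of the $K_i$, put $h(f)=\lim\deg(f_i)/H_i$, where $\deg f_i$ is the degree of the polar divisor. Define the fields
$$F=\{f:h(f)=0\}\ \subset\ \mathbb K=\{f:h(f)<\infty\}.$$
The field $F$ contains the ultrapower $\mathbf k$ of $k$, which is algebraically closed.

Let $\Gamma$ be the group of families $\varphi=(\varphi_i)$ of arbitrary functions $\varphi_i:C_i(k)\to\mathbb Z$, modulo those for which $\|\varphi_i\|=\sum_p|\varphi_i(p)|$ is negligible. Pointwise $\min$ and $\max$ make $\Gamma$ a lattice-ordered group. Write $\mathbf 1$ for the class of the constant function $1$, and put $\varphi^\pm=\max(\pm\varphi,0)$. When $\lim\|\varphi_i\|/H_i<\infty$, put
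$$\deg\varphi=\lim H_i^{-1}\sum_p\varphi_i(p).$$
A non-negative element of degree $0$ is zero.

There is a homomorphism $\operatorname{div}:\mathbb K^*\to\Gamma$ with kernel $F^*$, and $h(f)=\deg(\operatorname{div}f)^\pm$. We set $(\operatorname{div}0)^-=0$.

**We may take $F$ algebraically closed.** Let $F'=F(\alpha)$ have degree $m$ over $F$, and let $Q$ be the minimal polynomial of $\alpha$. By Gauss's lemma, a monic factor of $Q$ over the ultraproduct has coefficients in $F$. So $Q_i$ is irreducible for almost all $i$ and defines a cover $C_i'\to C_i$ of degree $m$.

This cover is branched only over the poles of the coefficients and the zeros of the discriminant. Hence its total ramification and its genus are negligible. Repeat the construction with $(C_i',mH_i)$. Since taking a trace does not increase the degree of the polar divisor, the resulting fields are $F'$ and $F'\otimes_F\mathbb K$. Pull-back with multiplicities gives a map $\Gamma\to\Gamma'$ that respects $\min$, $\operatorname{div}$, $\deg$ and $\mathbf 1$.

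We pass to the direct limit over all $F'$ and keep the notation $F,\mathbb K,\Gamma$. Any object of finite type over $F$ or $\mathbb K$ is defined at a finite level. After replacing the $C_i$ by the curves of that level, it spreads out to objects over $K_i$ for almost all $i$. We denote these by a subscript $i$.

### 2.2. The derivation and the places

By Riemann–Roch, choose a non-constant $z_i\in K_i$ of degree at most $g_i+1$. Then $\|\operatorname{div}dz_i\|$ is negligible, at every level. Hence $\delta=(d/dz_i)$ is a derivation of $\mathbb K$ that preserves $F$. Its field of constants is $\mathbf k$.

A *place* is a homomorphism $w$ from $\Gamma$ to a totally ordered abelian group that respects $\min$. Every abelian lattice-ordered group embeds, as a lattice-ordered group, in a product of totally ordered groups [Cl]. So inequalities in $\Gamma$ can be checked place by place.

Each place gives a valuation $w(f)=w(\operatorname{div}f)$ on $\mathbb K$, trivial on $F$, with valuation ring $O_w$ and maximal ideal $\mathfrak m_w$. We have
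$$\bigcap_wO_w=F.\tag{2.1}$$
Put $e_w=w(\mathbf 1)\ge0$. Call $w$ *finite* if $e_w>0$, and *infinite* if $e_w=0$.

**Lemma 2.1.** *(a) No value of $w$ lies strictly between $0$ and $e_w$.*

*(b) Let $f\in\mathbb K^*$. If $w(f)\neq0$, then $w(\delta f)=w(f)-e_w$. If $w(f)=0$, then $w(\delta f)\ge0$.*

*In particular $\delta O_w\subset O_w$. If $w$ is infinite, then $\delta f/f\in O_w$ for all $f\ne0$.*

*Proof.* Integer-valued functions satisfy $\min(\varphi^+,(\mathbf 1-\varphi)^+)=0$. This gives (a).

For (b) we may assume $\delta f\ne0$. The class $\psi=\operatorname{div}(\delta f/f)$ is represented by $\operatorname{div}(df_i/f_i)$. The form $df_i/f_i$ has simple poles at the zeros and poles of $f_i$, and no other poles. Therefore
$$\min(|\operatorname{div}f|,\,|\psi+\mathbf 1|)=0,\qquad \psi\ge-|\operatorname{div}f|.$$
Now apply $w$. ∎

### 2.3. Heights and integral points

Let $Y$ be a projective variety over a subfield of $F$, let $y\in Y(\mathbb K)$, and let $D$ be a Cartier divisor whose support does not contain $y$. For each place, $y$ extends to $\operatorname{Spec}O_w$. The image of the closed point is the *centre* of $w$.

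There is a unique $y^*D\in\Gamma$ such that
$$w(y^*D)=w(u(y))$$
whenever $u$ is a local equation of $D$ at the centre of $w$. Indeed, if rational functions $f_j$ generate $\mathcal O(D)$, take $-\min_j\operatorname{div}f_j(y)$, omitting vanishing terms. In general, write $D$ as a difference of two such divisors.

The construction is additive, functorial, and non-negative on effective divisors. Put
$$h_D(y)=\deg y^*D,\qquad n_D(y)=\deg\min(y^*D,\mathbf 1)\quad(\text{the latter for }D\ge0).$$
Then $h_D$ depends only on the linear equivalence class of $D$. By Lemma 2.1(a), the value of $\min(y^*D,\mathbf 1)$ at $w$ is $e_w$ if the centre lies on $D$, and $0$ otherwise. So $n_D$ depends only on the support of $D$. If $Y$ and $D$ are defined over $k$ and $y=(y_i)$, then
$$h_D(y)=\lim\frac{\deg y_i^*D}{H_i},\qquad n_D(y)=\lim\frac{\#\,y_i^{-1}(D)}{H_i}.\tag{2.2}$$

A $\mathbb K$-point of a quasi-projective scheme over a subfield of $F$ is *integral* if it is an $O_w$-point for every finite place $w$. Integrality is preserved by morphisms and lifts along proper morphisms.

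If $x=(x_i)\in X(\mathbb K)$ and $(s(x_i))$ is negligible, then $x$ is integral on $X$. To see this, write $\overline X\setminus X$ as an intersection of hypersurface sections $D_j$ not containing $x$. Then $\min(\mathbf 1,\min_j x^*D_j)$ is represented by the indicator functions of the sets $x_i^{-1}(\overline X\setminus X)$, so it is zero.

A point $y\in Y(\mathbb K)$ is *generic* if its image is the generic point of $Y$. We then identify the function field of $Y$ with a subfield of $\mathbb K$.

## 3. The main inequality and the differential equation

Sections 3–5 prove the following statement.

**Theorem 3.1.** *Let $G$ be a semi-abelian variety over $F$, and let $P\in G(\mathbb K)$ be integral.*

1. *The Zariski closure of $P$ over $F$ is a translate of a semi-abelian subvariety.*
2. *Let $Y$ be a smooth projective $F$-variety with an SNC divisor $D$. Let $y\in Y(\mathbb K)$ be a generic point such that $F(y)$ is a finite extension of $F(P)$. Then $h_{K_Y+D}(y)\le n_D(y)$.*

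Translate $P$ by an $F$-point so that its closure contains $0$, and replace $G$ by the subgroup generated by that closure. This does not change $F(P)$. We may therefore assume:

> **(ND)** No non-zero homomorphism from $G$ to an algebraic group over $F$ maps $P$ to an $F$-point.

Part (1) then says that $P$ is generic in $G$.

### 3.1. The logarithmic derivative

Write $G$ as an extension of an abelian variety $A$ by $\mathbb G_m^r$. Let
$$0\to W\to E_A\to A\to0$$
be the universal vector extension of $A$. Then $E=G\times_AE_A$ is the universal vector extension of $G$. In the category of commutative algebraic groups,
$$\operatorname{Hom}(E,\mathbb G_a)=\operatorname{Ext}^1(E,\mathbb G_a)=0.$$

We recall a standard construction [Bu, BP]. The first prolongation of $E$ with respect to $\delta$ is a commutative extension of $E$ by the vector group $\operatorname{Lie}E$. So it has a unique homomorphic section. Equivalently, there is a unique derivation $\xi_0$ of $\mathcal O_E$ that extends $\delta|_F$ and is compatible with the group law. Since $\operatorname{Hom}(E,\mathbb G_a)=0$, homomorphisms between such universal extensions, including tori, respect $\xi_0$.

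Identify $\operatorname{Lie}E$ with the space of invariant vector fields. For a differential $F$-algebra $(R,\delta)$ and $z\in E(R)$, define $\ell(z)\in\operatorname{Lie}E\otimes_FR$ by
$$\delta(f(z))=(\xi_0f)(z)+(\ell(z)f)(z)\tag{3.1}$$
for all local functions $f$ on $E$. The map $\ell$ is a group homomorphism, functorial in $R$ and $E$. On $\mathbb G_m$ it is $z\mapsto\delta z/z$. On $W=\operatorname{Lie}W$ it is the sum of coordinatewise differentiation and a linear map, so
$$\ell(cu)=c\,\ell(u)+(\delta c)\,u\qquad(u\in W(F),\ c\in R).\tag{3.2}$$

### 3.2. Lifting the point

**Lemma 3.2.** *The point $P$ has a lift $\widetilde P\in E(\mathbb K)$ such that:*

* *its image $\widetilde P_A$ in $E_A$ lies in $E_A(O_w)$ for every place $w$;*
* *$\widetilde P$ is integral;*
* *$v=\ell(\widetilde P)$ has coordinates in $F$.*

*Proof.* Let $P_A$ be the image of $P$ in $A$. Cover $A$ by affine open sets $U_0,\dots,U_n$, each containing $P_A$, and choose sections $\sigma_j:U_j\to E_A$. Put
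$$c_j=\sigma_0(P_A)-\sigma_j(P_A)\in W(\mathbb K)=\mathbb K^{\dim A}.$$
Let $\Delta_j\in\Gamma$ be the sum of the polar divisors of the affine coordinates of $P_A\in U_j$. Then $w(\Delta_j)=0$ if and only if $P_A\in U_j(O_w)$. Since $A$ is proper, $\min_j\Delta_j=0$. Subtracting the minimum from a set of representatives, we may represent the $\Delta_j$ by effective divisors $\Delta_{j,i}$ with no point common to all $j$.

For $p\in C_i$, let $j(p)$ be the least $j$ with $p\notin\Delta_{j,i}$. Then $j(p)=0$ for all but finitely many $p$, and $c_0=0$. Fix $p_i\in C_i$. Since $H^1(C_i,\mathcal O(2g_ip_i))=0$, there is $u_i\in K_i^{\dim A}$ such that $u_i+c_{j(p),i}$ is regular at $p$ for each $p\neq p_i$, and has pole order at most $2g_i$ for $p=p_i$.

Away from $p_i$, the poles of $u_i$ are bounded by those of the $c_{j,i}$, and at $p_i$ they are larger by at most $2g_i$. So $u=(u_i)$ lies in $W(\mathbb K)$. Put
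$$\widetilde P_A=\sigma_0(P_A)+u=\sigma_j(P_A)+(u+c_j).$$
Let $\Delta'_j$ be the sum of the polar divisors of the coordinates of $u+c_j$. Since $(g_i)$ is negligible, $\min_j(\Delta_j+\Delta_j')=0$ in $\Gamma$. So each $w$ kills some $\Delta_j+\Delta'_j$, and $\widetilde P_A\in E_A(O_w)$. The point $\widetilde P=(P,\widetilde P_A)$ is then integral.

If $w$ is finite, the coordinates of $v$ lie in $O_w$ because $\delta O_w\subset O_w$. If $w$ is infinite, lift $\widetilde P_A$ to a point $Q\in E(O_w)$. Then $\widetilde P-Q\in\mathbb G_m^r(\mathbb K)$, and both $\ell(Q)$ and $\ell(\widetilde P-Q)$ have coordinates in $O_w$ by Lemma 2.1. Now use (2.1). ∎

Put $\xi=\xi_0+v$. This is a derivation of $\mathcal O_E$, and by (3.1),
$$\delta(f(\widetilde P))=(\xi f)(\widetilde P).\tag{3.3}$$

## 4. There are no invariant subvarieties

We use the Lang–Néron theorem [Co]. For an abelian variety over $k(C)$, the rational points modulo the $k$-points of the trace form a finitely generated group. The Néron–Tate height $\hat h$ of a symmetric ample bundle vanishes on the $k$-points of the trace and is positive definite on that group tensored with $\mathbb R$.

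**Lemma 4.1.** *Let $A'$ be an abelian variety over $F$, with universal extension $0\to W'\to E_{A'}\to A'\to0$. Let $U\subset W'(F)$ be a linear subspace with $\ell(U)\subset U$. If $Q\in E_{A'}(\mathbb K)$ and $\ell(Q)\in U$, then the image $R$ of $Q$ in $A'$ lies in $A'(F)$.*

*Proof.* The hypotheses spread out to $(K_i,d/dz_i)$ for almost all $i$. We first show that $\hat h(R_i)=0$ for each such $i$. By the Lefschetz principle we may take $k=\mathbb C$ for this. We drop the index $i$ and work over a Zariski open set $C^\circ\subset C$ on which all the data are regular and $dz$ has no zero.

The kernel of the relative exponential map of $E_{A'}$ is the local system $\Lambda$ of first integral homology groups of the fibres of $A'$. We have $\operatorname{Lie}E_{A'}=\Lambda\otimes\mathcal O$, and $W'$ is the Hodge subbundle.

The pull-back of $\xi_0$ by $\exp$ is holomorphic and additive on fibres, hence linear on fibres. Therefore $\nabla=\ell\circ\exp$ is a connection. It kills $\Lambda$, so its flat sections form $\Lambda_{\mathbb C}$. Since $\exp$ is the identity on $W'$, the subbundle $U$ is $\nabla$-stable. Thus $U=\mathbb U\otimes\mathcal O$ for a local subsystem $\mathbb U\subset\Lambda_{\mathbb C}$.

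A polarization gives a flat Hermitian form on $\Lambda_{\mathbb C}$ that is definite on $W'$ and makes $W'$ orthogonal to $\overline{W'}$. Hence
$$\Lambda_{\mathbb C}=\mathbb U\oplus\mathbb U^\perp,\qquad \overline{\mathbb U}\subset\mathbb U^\perp .$$

On the universal cover of $C^\circ$, choose a logarithm $q$ of $Q$. As $\nabla q=\ell(Q)$ is a section of $U$, there is a section $u$ of $U$ on the universal cover with $\nabla u=\nabla q$. The section $q-u$ is flat. So the $\Lambda$-valued cocycle $\gamma\mapsto\gamma q-q$ of $\pi_1(C^\circ)$ is cohomologous, over $\mathbb C$, to the $\mathbb U$-valued cocycle $\gamma\mapsto\gamma u-u$. Its class lies in the summand $H^1(\mathbb U)$ of $H^1(\Lambda_{\mathbb C})$. Being real, it also lies in $H^1(\mathbb U^\perp)$. Hence it is zero.

The class in $H^1(\Lambda)$ is therefore torsion, so some multiple $NR$ with $N\ge1$ has a single-valued logarithm. Dividing this logarithm by $m$ gives a holomorphic section of the finite étale cover $[m]^{-1}(NR)\to C^\circ$, and such a section is algebraic. Thus $NR$ is divisible by every $m$ in the Mordell–Weil group. By Lang–Néron, $\hat h(R)=0$.

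Now restore the index, and embed $A'$ over $F$ by a symmetric very ample bundle. The usual proof that $h\circ[2]-4h$ is bounded uses finitely many polynomial identities, and the bound is linear in the heights of their coefficients. These coefficients lie in $F$. So $|h\circ[2]-4h|\le c_i$ on $A'_i(K_i)$ with $(c_i)$ negligible. Tate's telescoping sum gives
$$h(R_i)=|h(R_i)-\hat h(R_i)|\le c_i/3.$$
Hence $R\in A'(F)$. ∎

Call a closed subvariety of $E$ *invariant* if its ideal sheaf is stable under $\xi$. This can be checked at its generic point.

**Proposition 4.2.** *Under (ND), the only invariant subvariety of $E$ is $E$.*

*Proof.* Suppose not, and let $Z\subsetneq E$ be an invariant subvariety of minimal dimension. The field $L=F(Z)$ is a differential field under $\xi$. The generic point $z\in Z(L)$ satisfies $\ell(z)=v$.

*Step 1: the constants of $L$ are $\mathbf k$.* Suppose that $f\in L\setminus F$ and $\xi f=0$. On an affine open subset of $Z$ where $f$ is regular, it takes some value $c\in k$. The ideal $(f-c)$ is stable under $\xi$. In characteristic $0$, so are its minimal primes. This contradicts the minimality of $Z$.

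*Step 2: a Picard–Vessiot extension.* Since $\xi_0$ is compatible with the group law, $\nabla\theta=[\xi,\theta]=[\xi_0,\theta]$ is an invariant vector field for each $\theta\in\operatorname{Lie}E$. This makes $\operatorname{Lie}E$ a differential module over $F$.

By Step 1, there is a Picard–Vessiot extension $L'/L$ that trivializes this module and has constants $\mathbf k$. Let $F'\subset L'$ be generated over $F$ by the coordinates of a horizontal basis. Then $F'/F$ is a Picard–Vessiot extension. By the torsor theorem [PS, Theorem 1.28], $F'$ is the function field of a torsor under a linear algebraic group. Since $F$ is algebraically closed, it is the function field of a connected linear algebraic group over $F$, which is a rational variety. Hence
$$A'(F')=A'(F)\quad\text{for every abelian variety $A'$ over $F$.}\tag{4.1}$$

*Step 3: if $\Sigma\subset E$ is the stabilizer of $Z$, then the image of $z$ in $E/\Sigma$ is defined over $F'$.* Let $\mathcal D=\operatorname{Sym}(\operatorname{Lie}E)$ be the algebra of invariant differential operators, with $\nabla=[\xi,\cdot\,]$. Let $\overline{L'}$ be an algebraic closure of $L'$, and write $\delta$ for its derivation. For $z'\in Z(\overline{L'})$ put
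$$J(z')=\{\theta\in\mathcal D\otimes_F\overline{L'}:(\theta f)(z')=0\text{ for all local sections $f$ of the ideal of }Z\}.$$
In characteristic $0$, $\mathcal D$ is the continuous dual of the completed local ring of $E$ at $0$. The space $J(z')$ is the annihilator of the ideal of $Z-z'$. Since $Z$ is geometrically irreducible, $J(z')$ determines $Z-z'$.

At the point $z$ we have
$$\delta\bigl((\theta f)(z)\bigr)=((\nabla\theta)f)(z)+(\theta\,\xi f)(z).$$
As $Z$ is invariant, this shows that $J(z)$ is $\nabla$-stable. The module $\mathcal D\otimes\overline{L'}$ has a horizontal basis defined over $F'$. A stable subspace is spanned by $\mathbf k$-linear combinations of that basis. So $J(z)$ is defined over $F'$.

For $\sigma\in\operatorname{Aut}(\overline{L'}/F')$ we get $J(\sigma z)=\sigma J(z)=J(z)$. Hence $Z-\sigma z=Z-z$, that is, $\sigma z-z\in\Sigma(\overline{L'})$. This proves the claim.

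Let $A'$ be the quotient of $A$ by the image of $\Sigma$.

*Step 4: the case $A'\ne0$.* By Step 3 and (4.1), the image of $z$ in $A'$ is an $F$-point. Let $\phi:E\to E_{A'}$ be the natural homomorphism. We can write
$$\phi(z)=a+\sum_jc_ju_j,$$
where $a\in E_{A'}(F)$, $u_j\in W'(F)$, and $1,c_1,c_2,\ldots\in L$ are linearly independent over $F$. Let $U$ be the span of the $u_j$. The vector $v'=d\phi(v)-\ell(a)$ has coordinates in $F$, and by (3.2),
$$v'\equiv\sum_jc_j\,\ell(u_j)\pmod{U\otimes_F L}.$$
Linear independence gives $v'\in U$ and $\ell(u_j)\in U$ for all $j$. So $\ell(U)\subset U$.

The point $Q=\phi(\widetilde P)-a$ also satisfies $\ell(Q)=v'$. By Lemma 4.1, the image of $P$ in $A'$ is an $F$-point. This contradicts (ND).

*Step 5: the case $A'=0$.* Now $\Sigma$ surjects onto $A$, so $E/\Sigma$ is a quotient of $\mathbb G_m^r\times W$. Since $\operatorname{Hom}(E,\mathbb G_a)=0$, it is a torus. The subvariety $Z/\Sigma$ of this torus is proper and closed. So some non-trivial $F$-linear combination of characters of $E$ vanishes on $Z$.

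Choose one with the fewest terms, and normalize it as $1+\sum_{\lambda\ne1}a_\lambda\lambda$. Some $a_\lambda$ is non-zero. We have $\xi\lambda=d\lambda(v)\lambda\in F\lambda$. Applying $\xi$ therefore gives a shorter relation on $Z$, which must be trivial. Thus $\xi(a_\lambda\lambda)=0$ on $E$.

By (3.3), $a_\lambda\lambda(\widetilde P)\in\mathbf k$, so $\lambda(\widetilde P)\in F$. The character $\lambda$ kills $W$, so it is a non-trivial character of $G$. This contradicts (ND). ∎

By (3.3), the closure of $\widetilde P$ is invariant. So $\widetilde P$ is generic in $E$, and $P$ is generic in $G$. This proves Theorem 3.1(1). From now on $F(E)\subset\mathbb K$, and $\delta$ restricts to $\xi$ on $F(E)$.

## 5. The places

Let $Y,D,y$ be as in Theorem 3.1(2), so that $F(G)\subset F(Y)\subset\mathbb K$. Let $G^\nu$ be the normalization of $G$ in $F(Y)$.

**Lemma 5.1.** *Let $w$ be a finite place that is non-trivial on $F(Y)$. Then $w=e_w\operatorname{ord}_{\Delta'}$ on $F(Y)$ for a prime divisor $\Delta'\subset G^\nu$, and $G^\nu\to G$ is étale at the generic point of $\Delta'$.*

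*Proof.* Since $\widetilde P$ is integral, $w$ has a centre on $E$. We first show that this centre has codimension at most $1$.

Suppose not. Let $R=F[x_1,\dots,x_n]$ be the ring of an affine neighbourhood of the centre. Write $\mathfrak p=R\cap\mathfrak m_w=(f_1,\dots,f_l)$ with all $f_j\ne0$. Consider
$$\varphi=\Bigl(\min(\mathbf 1,\operatorname{div}f_1,\dots,\operatorname{div}f_l)-\sum_j(\operatorname{div}x_j)^-\Bigr)^+\in\Gamma .$$
By Lemma 2.1(a), a place $w'$ has $w'(\varphi)>0$ exactly when $w'$ is finite, $R\subset O_{w'}$ and $\mathfrak p\subset\mathfrak m_{w'}$. In that case $w'(\varphi)=e_{w'}$. In particular $w(\varphi)>0$, so $\varphi\ne0$.

Let $d=\dim E$, and let $R_m\subset R$ be the span of the monomials of degree at most $m$. Then $\dim R_m\ge m^d/d!$, while the image of $R_m$ in $R/\mathfrak p$ has dimension $O(m^{d-2})$. Choose $b\ge1$ with $\xi R_m\subset R_{m+b}$ for all $m$.

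Fix an integer $q\ge1$, and impose on $f\in R_m$ the conditions
$$\xi^jf\in\mathfrak p\qquad(0\le j<qm).$$
By Leibniz's rule, the map $f\mapsto\xi^jf\bmod\mathfrak p$ is $F$-linear on the subspace where the preceding conditions hold. So the conditions define a subspace of codimension at most
$$qm\cdot O\bigl((m+bqm)^{d-2}\bigr)=O_q(m^{d-1}).$$
For large $m$ it contains some $f\neq0$.

If $w'(\varphi)>0$, then $w'(\delta^jf)>0$ for $0\le j<qm$. Lemma 2.1 then gives $w'(f)\ge qm\,e_{w'}$. Hence $qm\,\varphi\le(\operatorname{div}f)^+$, and
$$qm\deg\varphi\le h(f)\le m\sum_jh(x_j).$$
As $q$ is arbitrary, $\deg\varphi=0$. So $\varphi=0$, a contradiction.

The valuation $w$ is non-trivial on $F(G)$, so the closure $\Delta$ of its centre on $G$ is a proper subvariety. The map $E\to G$ is smooth with connected fibres. By what we have just shown, $\Delta$ is a prime divisor, and the centre on $E$ is the generic point of its preimage.

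A local equation $u$ of $\Delta$ is a uniformizer at that point. By Proposition 4.2 the preimage of $\Delta$ is not invariant, so $\xi u$ is a unit there. Thus $w(\delta u)=0$, and Lemma 2.1(b) gives $w(u)=e_w$.

So $w=e_w\operatorname{ord}_\Delta$ on $F(G)$. Its extension to $F(Y)$ corresponds to a prime divisor $\Delta'\subset G^\nu$ over $\Delta$. By Lemma 2.1(a) the ramification index is $1$. In characteristic $0$ this means that $G^\nu\to G$ is étale at the generic point of $\Delta'$. ∎

Each $\theta\in\operatorname{Lie}G$ is a derivation of $F(G)$, and it extends uniquely to finite extensions.

**Lemma 5.2.** *If $w$ is infinite, then $w(\theta f)\ge w(f)$ for all $f\in F(Y)$ and all $\theta\in\operatorname{Lie}G$.*

*Proof.* *Step 1: $w$ is trivial on $F_1=F(E_A)$.* By Lemma 3.2, $w$ has a centre on $E_A$. By functoriality, $\xi$ descends to a derivation of $\mathcal O_{E_A}$. Since $\delta\mathfrak m_w\subset\mathfrak m_w$, the ideal of the centre is stable under this derivation. The preimage in $E$ of the closure of the centre is therefore invariant. By Proposition 4.2, the centre is the generic point.

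*Step 2: $w$ is monomial.* Choose a rational section $\sigma$ of $G\to A$, and write $P=\sigma(P_A)+\tau$ with $\tau=(\tau_1,\dots,\tau_r)\in\mathbb G_m^r(\mathbb K)$. Then $F(G)=F(A)(\tau)$, and the $\tau_j$ are algebraically independent over $F_1$. Since $\widetilde P-\tau\in E(F_1)$ and $\ell(\widetilde P)=v$, we have $\delta\tau_j/\tau_j\in F_1$. We claim that for Laurent polynomials over $F_1$,
$$w\Bigl(\sum_\mu a_\mu\tau^\mu\Bigr)=\min_{a_\mu\ne0}w(\tau^\mu).\tag{5.1}$$

Take a counterexample with the fewest terms. All its terms have the same valuation, since terms of larger valuation could be discarded. Dividing by one term, we get
$$f=1+\sum_{\mu\ne0}a_\mu\tau^\mu,$$
where $w(f)>0$, the sum is non-empty, and each term has valuation $0$. No term $a_\mu\tau^\mu$ of the sum lies in $\mathbf k$, so its derivative is a non-zero element of $F_1\tau^\mu$. But $w(\delta f)=w(f)>0$. So $\delta f$ is a shorter counterexample. This proves (5.1).

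An invariant vector field $\theta$ preserves $F(A)$. The function $\theta\tau_j/\tau_j$ is invariant under $\mathbb G_m^r$, so it lies in $F(A)$. By (5.1), the inequality $w(\theta f)\ge w(f)$ holds on $F(A)[\tau^{\pm1}]$. Since logarithmic derivatives are additive, it holds on $F(G)$.

*Step 3: the finite extension.* We use ramification theory in residue characteristic $0$ [EP, Chapter 5]. Let $M$ be the Galois closure of $F(Y)/F(G)$. Extend $w$ from $F(Y)$ to $M$, and let $M_1$ be the inertia field.

The valuation ring of $M_1$ is a localization of an étale algebra over that of $F(G)$, so $\theta$ preserves it. The two fields have the same value group. Hence the inequality holds on $M_1$.

The extension $M/M_1$ is abelian and totally tamely ramified, and $M_1$ contains all roots of unity. So $M$ has an $M_1$-basis of radicals $b_j$ whose values are distinct modulo $w(M_1^*)$. For $a_j\in M_1$, a power of $a_jb_j$ lies in $M_1$, so the inequality holds for $a_jb_j$. Finally $w(\sum a_jb_j)=\min w(a_jb_j)$, so it holds on $M$. ∎

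**Proof of Theorem 3.1(2).** Let $n=\dim Y=\dim G$. Take a basis $\theta_1,\dots,\theta_n$ of $\operatorname{Lie}G$, and let $\omega$ be the dual invariant $n$-form. View $\omega$ as a rational form on $Y$, and take $K_Y$ to be its divisor. We prove that
$$y^*(K_Y+D)\le\min(y^*D,\mathbf 1)\quad\text{in }\Gamma.\tag{5.2}$$
The theorem follows by taking degrees.

Fix a place $w$. Near its centre on $Y$, choose étale coordinates $y_1,\dots,y_n$ such that $D=\{y_1\cdots y_a=0\}$ and $y_1,\dots,y_a$ vanish at the centre. Define $J\in F(Y)^*$ by
$$\frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_a}{y_a}\wedge dy_{a+1}\wedge\dots\wedge dy_n=J\,\omega .$$
Then $J^{-1}$ is a local equation of $K_Y+D$. We must show that $w(J)\ge-e_w$, and that $w(J)\ge0$ if $a=0$. This is clear if $w$ is trivial on $F(Y)$.

Suppose that $w$ is infinite. The function $J$ is a determinant with entries $\theta_ly_j/y_j$ for $j\le a$ and $\theta_ly_j$ for $j>a$. These lie in $O_w$ by Lemma 5.2. So $w(J)\ge0$.

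Suppose that $w$ is finite and non-trivial on $F(Y)$. Take $\Delta'$ from Lemma 5.1, with uniformizer $u$. By étaleness, $\omega$ has neither a zero nor a pole along $\Delta'$. Each $dy_j$ is regular along $\Delta'$, and each $dy_j/y_j$ is an integer multiple of $du/u$ plus a regular form. So the wedge product has at most a simple pole, and no pole if $a=0$. This proves (5.2). ∎

## 6. Proofs of Theorems A and B

We use the following result of Kawamata [K, Theorems 26 and 27]. It holds over $F$ by the Lefschetz principle.

> Let $V$ be a normal variety with a finite morphism to a semi-abelian variety. Then its logarithmic Kodaira dimension satisfies $\overline\kappa(V)\ge0$. If $\overline\kappa(V)=0$, then $V$ has a finite étale cover that is a semi-abelian variety.

**Proof of Theorem A.** Suppose that the theorem fails. Then for each $i\in\mathbb N$ there is $x_i\in X(k(C_i))$ with $x_i\notin\mathrm{Sp}(X_{\pi(x_i)})$ and $h(x_i)>i\,\chi(x_i)$. Apply §2 with a non-principal ultrafilter and $H_i=h(x_i)$.

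We obtain an integral point $x\in X(\mathbb K)$ with $t=\pi(x)\in T(F)$. The point $x$ has height $1$, so $x\notin X(F)$. Let $V$ be the normalization of the closure of $x$ in the $F$-scheme $X_t$. Then $\dim V>0$, and $V$ is finite over a semi-abelian variety $G$ over $F$. The image $P\in G(\mathbb K)$ of $x$ is integral, and $F(x)$ is finite over $F(P)$.

Choose a smooth projective $Y$ with an SNC divisor $D$ and a proper birational morphism $Y\setminus D\to V$. The point $x$ lifts to a generic point $y$ of $Y$, which is integral on $Y\setminus D$. So $n_D(y)=0$, and Theorem 3.1 gives $h_{K_Y+D}(y)\le0$.

If $f\in F(Y)$ is a ratio of two non-zero sections of $m(K_Y+D)$, with $m\ge1$, then
$$h(f)\le m\,h_{K_Y+D}(y)\le0.$$
Hence $f\in F$. Therefore $\overline\kappa(V)\le0$.

By Kawamata's theorem, $x$ lies in the image of a finite morphism from a positive-dimensional semi-abelian variety over $F$ to $X_t$. Spreading out, $x_i\in\mathrm{Sp}(X_{\pi(x_i)})$ for almost all $i$. This is a contradiction. ∎

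**Proof of Theorem B.** Suppose that the theorem fails for some $\varepsilon$. Let $I$ be the directed set of pairs $i=(Z,m)$, where $D\subset Z\subsetneq\overline X$ is closed and $m\ge1$. For each $i$, choose $x_i\in(X\setminus Z)(k(C_i))$ that violates the inequality with $c=m$. Take an ultrafilter containing all the sets $\{i':i'\ge i\}$, and put $H_i=h(x_i)$.

There is a constant $c_0$ with $\deg x_i^*(K_{\overline X}+D)\le c_0H_i$. Hence $H_i>0$ and $(\chi(x_i))$ is negligible. We obtain an integral point $x\in X(\mathbb K)$, generic over $k$, with $t=\pi(x)\in T(F)$.

For an algebraically closed field $k\subset\Omega\subset F$, define an *$\Omega$-counterexample* to be a triple $(Y,D_Y,y)$ such that:

* $Y$ is a smooth projective $\Omega$-variety and $D_Y$ is an SNC divisor;
* $y\in Y(\mathbb K)$ is generic over $\Omega$, and $\Omega(y)=\Omega(x)$;
* $h_{K_Y+D_Y}(y)\ge n_{D_Y}(y)+\varepsilon$.

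By (2.2), $(\overline X,D,x)$ is a $k$-counterexample.

*Claim. Suppose that there is an $\Omega$-counterexample. Let $b\subset F\cap\Omega(x)$ be finite, and let $\Omega'$ be the algebraic closure of $\Omega(b)$ in $F$. Then there is an $\Omega'$-counterexample.*

The inclusion $\Omega(b)\subset\Omega(Y)$ gives a dominant rational map from $Y$ to a smooth projective variety $S$. Resolve it by a birational morphism $\rho:Y'\to Y$, with $Y'$ smooth and projective and $D'=\rho^{-1}(D_Y)_{\rm red}$ an SNC divisor. Logarithmic forms pull back to logarithmic forms, so $K_{Y'}+D'-\rho^*(K_Y+D_Y)$ is effective. Also $n_{D'}(y)=n_{D_Y}(y)$. So $(Y',D',y)$ is again an $\Omega$-counterexample.

The point $y$ maps to a geometric generic point of $S$ with values in $\Omega'$. Let $Y''$ be the component of the fibre over this point that contains $y$. By generic smoothness, $Y''$ is smooth, $D'|_{Y''}$ is SNC, and $K_{Y''}\sim K_{Y'}|_{Y''}$. Comparing transcendence degrees shows that $y$ is generic in $Y''$ over $\Omega'$. Functoriality of heights and counting functions now proves the claim.

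Apply the claim to generators of $k(t)$. We get an $\Omega$-counterexample with $\Omega=\overline{k(t)}$. By hypothesis, the component of the geometric generic fibre that contains $x$ maps to a semi-abelian variety $G$ over $\Omega$, generically finitely onto its image. The image $P\in G(\mathbb K)$ of $x$ is integral, and $\Omega(x)/\Omega(P)$ is finite.

By Theorem 3.1(1), the closure of $P$ over $F$ is a translate of a semi-abelian subvariety $G'\subset G_F$. This subgroup is defined over $\Omega$, because it is the closure of its torsion points. The image of $P$ in $G/G'$ therefore has coordinates in $F\cap\Omega(x)$.

Apply the claim to these coordinates. We get an $\Omega'$-counterexample $(Y,D_Y,y)$ with
$$\dim Y=\operatorname{trdeg}_{\Omega'}\Omega'(P)\le\dim G'=\operatorname{trdeg}_FF(y).$$
So $y$ is generic in $Y_F$, and $F(y)=F(x)$ is finite over $F(P)$. This contradicts Theorem 3.1(2). ∎

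## 7. Proofs of the corollaries

Changing $\overline X$ or $\overline T$ changes $h(x)$ and $h(t)$ by bounded factors and does not change $s(x)$. Changing the model of $\overline V$ changes Weil heights and the functions $N_D$ by $O(1)$.

**Proof of Corollary 1.** For (a), spread $V$ out to $X\to T$, where $T\subset B$ is open. For $T$ small enough, every geometric fibre is finite over a semi-abelian variety. Put $n=[K':K]$. Then $h(t)=O(n)$ and $s(x)\le nN_\partial(x)+O(n)$, so
$$\chi(x)=O\bigl(n\,(1+d(K')+N_\partial(x))\bigr).$$
Apply Theorem A and divide by $n$.

For (b), choose a smooth projective model of $\overline V$ in which the closure of $D$ is SNC. Its canonical class restricts to $K_{\overline V}$ on the generic fibre. Apply Theorem B in the same way. ∎

**The gcd and abc inequalities.** Let $\rho:V\to A$ be a birational morphism from a smooth projective variety to an abelian variety over $K$. Then $K_V$ is effective and contains every exceptional divisor. So Corollary 1(b) with $D=0$ bounds the height attached to any exceptional divisor by $\varepsilon\,\mathrm{ht}+c(1+d(K'))$, outside a proper closed subset. When $\rho$ is a log resolution of a subscheme of codimension at least $2$, this is the gcd inequality.

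When $\rho$ is a log resolution of a reduced divisor $D_0$, the divisor $\rho^*D_0-\rho^{-1}(D_0)_{\rm red}$ is exceptional. Using (b) again, with $D=\rho^{-1}(D_0)_{\rm red}$, gives the abc inequality
$$\mathrm{ht}_{D_0}(x)\le N_{D_0}(x)+\varepsilon\,\mathrm{ht}(x)+c\,(1+d(K'))$$
outside a proper closed subset.

**Proof of Corollary 2.** Choose $\overline X$ so that $\pi$ extends to $\overline X\to\overline T$. Since $X\to T$ is proper, the boundary of $X$ is the preimage of that of $T$. So $s(x)=O(h(t))$. By Theorem A, the points to be counted satisfy $h(x)\le b'$, with $b'$ independent of $(C,t)$.

Take a family of curves, over a base of finite type, that contains every curve of genus at most $b$. The maps $t$ with $h(t)\le b$, and the maps $x$ with $h(x)\le b'$ and $h(\pi x)\le b$, are parametrized by relative Hom schemes of finite type. Composition with $\pi$ is a morphism between them.

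If $\mathcal A_t$ has trivial trace, then by Lang–Néron it has finitely many rational points of bounded height. As $X\to\mathcal A$ is finite, the fibre of this morphism over $(C,t)$ is finite. The finite fibres of a morphism between $k$-schemes of finite type have bounded cardinality. ∎

**Proof of Corollary 3.** Spread $V\to V'$ out to a morphism $\pi:X\to T$ of smooth $k$-varieties. Choose $\overline X$ smooth, with SNC boundary $D$, such that $\pi$ extends to $\overline X\to\overline T$. The divisor $K_{\overline X}+D$ is big on the generic fibre. So for some $m,m'\ge1$ the class
$$m(K_{\overline X}+D)+m'\pi^*\mathcal O(1)-\mathcal O(1)$$
is effective. Theorem B with $\varepsilon=1/(2m)$ gives $h(x)=O(\chi(x))$ outside a proper closed subset.

If $x$ is integral at a point of $C$, then so is $t=\pi(x)$. So (LV) for $V'$ gives
$$h(t)=O\bigl([K':K]+g(C)+s(x)\bigr)$$
outside a proper closed subset. Together these two bounds give (LV) for $V$.

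Finally, let $V$ be a surface as in the statement. We may replace $K$ by a fixed finite extension $K_1$, since the genus of $K'K_1$ is $O(g(C)+[K':K])$. So we may assume that the quasi-Albanese map of $V$ is defined over $K$.

If its image is a surface, apply the first assertion with $V'$ a point. Otherwise, let $V'$ be the normalization of the image. This curve generates a semi-abelian variety of dimension at least $2$, so it is of log general type. The components of the geometric generic fibre of $V\to V'$ are of log general type because $V$ is. Curves of log general type have maximal Albanese dimension. Apply the first assertion to $V'\to\operatorname{Spec}K$, and then to $V\to V'$. ∎
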